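\documentclass[12pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Matching theorems for sets and multisets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$, $s$ and $n$ be positive integers. The Erd\H{o}s matching conjecture predicts the size of the largest family of $k$-subsets of an $n$-set with no $s+1$ pairwise disjoint members. We prove that there is an absolute constant $s_0$ such that the conjecture holds for every $k$ whenever $s\geq s_0$ and $n\geq (s+1)(k+1)$. The problem is trivial for $n<(s+1)k$, so for each $k$ and each $s\ge s_0$ only $s+1$ values of $n$ remain. We also find the extremal families when $n>(s+1)(k+1)$, and we deduce the corresponding theorem for $k$-multisets of an $m$-set when $m\geq s(k+1)+2$.
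\end{abstract}

\section{Introduction}\label{intro}

In this paper, we study families of $k$-sets and $k$-multisets in which at most $s$ members are pairwise disjoint. Meagher and Purdy~\cite{MP} showed that bounds for such families pass from sets to multisets, so the range of their theorem is governed by what is known about the Erd\H{o}s matching conjecture. We prove that conjecture for all $k$ and all $n\geq(s+1)(k+1)$, provided that $s$ exceeds an absolute constant.

The proof has three parts. We first show that a large family either has a fractional matching with room to spare or is close to the conjectured extremal family. We then round the fractional matching. This is the main difficulty when $k$ is much larger than $s$, and we overcome it by cancelling the fluctuations of a random sample with a pair of nearly opposite sets, which is found in a Gaussian model. Finally, we treat families that are close to the extremal one.

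Section~\ref{intro} continues with notation, earlier work and the statements of our theorems. The known results that we need are collected in Section~\ref{known}. Fractional matchings are constructed in Section~\ref{frac} and rounded in Section~\ref{round}. The theorem for sets is proved in Section~\ref{sets} and the theorem for multisets in Section~\ref{multi}. Section~\ref{open} describes what remains open.

\subsection{Notation and definitions}

We write $[x,y]$ for the set of integers $i$ with $x\le i\le y$, and $[y]$ for $[1,y]$. The \textsl{density} $d(\F)$ of a family $\F\subseteq\binom Yk$ is $|\F|/\binom{|Y|}{k}$. Its \textsl{matching number} $\nu(\F)$ is the largest number of pairwise disjoint members, and its \textsl{shadow} $\partial\F$ consists of the $(k-1)$-subsets of its members. The family of all $k$-subsets of $[n]$ that meet a set $S$ is denoted by $\C_S$. Given weights $w_1,\dots,w_n$, we write $\bar w$ for their mean and put $w(A)=\sum_{v\in A}w_v$.

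A $k$-multiset of $[m]$ consists of $k$ elements of $[m]$, with repetition allowed. Its \textsl{support} is the set of elements that occur in it, and two multisets are disjoint if their supports are.

The symbols $E,E',E_0,E_1,\dots$ denote independent exponential random variables of mean $1$, and $\gamma$ is the standard Gaussian measure. We put $x_+=\max\{x,0\}$ and $x_-=\max\{-x,0\}$.

\subsection{Background}

In 1965, Erd\H{o}s~\cite{E} conjectured that if $n\geq(s+1)k$ and $\F\subseteq\binom{[n]}k$ has $\nu(\F)\le s$, then
\begin{equation}\label{emc}
|\F|\leq\max\left\{\binom{(s+1)k-1}{k},\ \binom nk-\binom{n-s}k\right\}.
\end{equation}
The two terms count the $k$-subsets of $[(s+1)k-1]$ and the members of $\C_{[s]}$. For $n\geq(s+1)(k+1)$ the second term is the maximum, since it is at least $s\binom{n-s}{k-1}\geq s\binom{(s+1)k-1}{k-1}=\binom{(s+1)k-1}k$.

The case $s=1$ is the Erd\H{o}s--Ko--Rado theorem~\cite{EKR}. The case $k=2$ is due to Erd\H{o}s and Gallai~\cite{EG}, and the case $k=3$ to Frankl~\cite{F17}. For general $k$, Erd\H{o}s proved~\eqref{emc} for large $n$. It was later proved for $n>2k^3s$ in~\cite{BDE}, for $n>3k^2s$ in~\cite{HLS}, and for $n\geq(2s+1)k-s$ in~\cite{F13}. The best range that we know of in which $k$ is unrestricted is the following.

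\begin{theorem}[Frankl and Kupavskii~\cite{FK}]\label{FK}
There is an absolute constant $s_0$ such that~\eqref{emc} holds whenever $s\geq s_0$ and $n\geq\frac53sk-\frac23s$.
\end{theorem}

The fractional form of the conjecture is a question about tails of sums of independent random variables~\cite{AFH}. By answering that question, Chi, Sun and Wang recently settled the case in which $s$ is large compared with $k$.

\begin{theorem}[Chi, Sun and Wang~\cite{CSW}]\label{CSW}
For each $k\geq3$ there is an $s_0(k)$ such that~\eqref{emc} holds whenever $s\geq s_0(k)$ and $n\geq(s+1)k$.
\end{theorem}

A proof of the whole conjecture was announced in~\cite{Mi}. Later work, including~\cite{CSW}, treats the conjecture as open, and so do we. Neither preprint is used below.

Our main result replaces the coefficient $\frac53$ in Theorem~\ref{FK} by $1$, which is best possible. Unlike Theorem~\ref{CSW}, it allows $k$ to be arbitrarily large compared with $s$.

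\begin{theorem}\label{main}
There is an absolute constant $s_0$ with the following property. Let $s\geq s_0$, $k\geq1$ and $n\geq(s+1)(k+1)$. If $\F\subseteq\binom{[n]}k$ and $\nu(\F)\leq s$, then
\[|\F|\leq\binom nk-\binom{n-s}k.\]
Moreover, if $n>(s+1)(k+1)$, equality holds if and only if $\F=\C_S$ for some $s$-set $S$.
\end{theorem}

Meagher and Purdy~\cite{MP} proved the conclusion of the next theorem for all $s$ when $m>(2k-1)s$.

\begin{theorem}\label{mainmulti}
Let $s\geq s_0$, $k\ge1$ and $m\geq s(k+1)+2$. If $\G$ is a family of $k$-multisets of $[m]$ with no $s+1$ pairwise disjoint members, then
\[|\G|\leq\binom{m+k-1}k-\binom{m-s+k-1}k.\]
Moreover, if $m>s(k+1)+2$, equality holds if and only if $\G$ consists of all $k$-multisets that meet a fixed $s$-subset of $[m]$.
\end{theorem}

\section{Theorems for set systems and random variables}\label{known}

The $(i,j)$-shift of a family, for $i<j$, replaces $j$ by $i$ in each member for which this produces a $k$-set not already present. Shifts preserve the size of a family and do not increase its matching number~\cite{F87}. Repeated shifts lead to a \textsl{shifted} family, meaning one that contains $\{b_1<\dots<b_k\}$ whenever it contains a set $\{a_1<\dots<a_k\}$ with $b_i\leq a_i$ for all $i$. The following criterion is standard.

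\begin{lemma}\label{prefix}
Let $\F\subseteq\binom{[n]}k$ be shifted. If $A_1,\dots,A_q\in\F$, not necessarily distinct, satisfy $\sum_i|A_i\cap[l]|\leq l$ for all $l\in[n]$, then $\nu(\F)\geq q$.
\end{lemma}
\begin{proof}
List the $qk$ elements of these sets, with repetitions, in increasing order. The $j$th entry is at least $j$. Replacing it by $j$, for each $j$, gives $q$ disjoint members of $\F$.
\end{proof}

\begin{theorem}[Frankl~\cite{F13}]\label{shadow}
Every $\F\subseteq\binom{[n]}k$ satisfies $|\F|\leq\nu(\F)\,|\partial\F|$.
\end{theorem}

For a non-zero vector $a=(a_0,\dots,a_k)$, define
\[K(a)=\PP\Big(\sum_i a_iE_i\leq0\Big),\qquad \mu(a)=\sum_ia_i,\qquad \sigma(a)^2=\sum_ia_i^2.\]
We also put $a^*=\max\{0,a_0,\dots,a_k\}$ and $\tau(a)^2=\sigma(a)^2-(a^*)^2$.

The next theorem is a special case of a conjecture of Gaffke that was proved by Vlassis and Thomas. Since their work is recent, we include a proof, which follows their argument.

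\begin{theorem}[Vlassis and Thomas~\cite{VT}]\label{VT}
Let $w_1,\dots,w_n\geq0$ with $\bar w>0$. Let $y_1,\dots,y_k$ be independent and uniform in $[n]$, and put
\[a=(-\bar w,\ w_{y_1}-\bar w,\ \dots,\ w_{y_k}-\bar w).\]
Then $\PP(K(a)\leq x)\leq x$ for all $x\in[0,1]$.
\end{theorem}
\begin{proof}
We may take $\bar w=1$. For $i\geq1$, the law of $a_i$ is a mixture of laws of mean zero that take at most two values, each at least $-1$. Condition on the components of these mixtures and delete the variables that are identically zero. We may then assume that $a_i$ takes the values $-u_i<0$ and $v_i>0$, the latter with probability $p_i=u_i/(u_i+v_i)$, where $1\geq u_1\geq\dots\geq u_k$. For $H\subseteq[k]$, let
\[Z_H=E_0+\sum_{i\notin H}u_iE_i-\sum_{i\in H}v_iE_i,\qquad K_H=\PP(Z_H\geq0).\]
Then $K(a)=K_H$ for the random set $H=\{i:a_i>0\}$.

A chain $\emptyset=H_0\subset\dots\subset H_k=[k]$ carries a probability measure in which $\{H_j,\dots,H_k\}$ has mass $K_{H_j}$. We claim that, for each increasing function $g$, one of these measures gives $g$ a mean of at least $\EE g(H)$. The theorem follows by taking $g$ to be the indicator of $K_H\leq x$, an event of mass at most $x$ in every chain.

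We use induction on $k$, the case $k=0$ being trivial. Write $u,v,p$ for $u_k,v_k,p_k$. Let $W$ be a linear combination of independent exponential variables in which $E_0$ has coefficient $1$. Write $f(W)$ for its density at $0$, and put $r(W)=f(W)/f(W-vE')$ with $E'$ independent of $W$. A comparison of characteristic functions gives
\begin{equation}\label{transfer}
\PP(W+xE\geq0)-\PP(W+yE\geq0)=(x-y)f(W+xE+yE').
\end{equation}
The likelihood ratio order is preserved by adding an independent variable with a log-concave density~\cite[Theorem 1.C.9]{SS}. Hence lowering a coefficient of $W$ lowers $W$ in this order. Since $f(W-vE')$ is a weighted average of the density of $W$ over $[0,\infty)$, lowering a coefficient cannot decrease $r(W)$.

Apply the induction hypothesis to the function $(1-p)g(H)+pg(H\cup\{k\})$ of $H\subseteq[k-1]$. This gives a chain $H_0,\dots,H_{k-1}$, with corresponding variables $Z_0,\dots,Z_{k-1}$ formed without the index $k$. Put
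\[F_j=\PP(Z_j\geq0),\quad A_j=\PP(Z_j+uE\geq0),\quad B_j=\PP(Z_j-vE\geq0),\]
and $F_k=B_k=0$. By~\eqref{transfer},
\[t_j:=\frac{A_j-F_j}{A_j-B_j}=p\,r(Z_j+uE).\]
Thus $0=t_0\leq\dots\leq t_{k-1}\leq t_k:=1$. Choose a random $I\in[0,k-1]$ with $\PP(I<j)=t_j$, and form the chain
\[H_0,\dots,H_I,\ H_I\cup\{k\},\dots,H_{k-1}\cup\{k\}.\]
On average, the sets containing $H_j$ have mass $(1-t_j)A_j+t_jB_j=F_j$. So $H_j$ and $H_j\cup\{k\}$ together have average mass $F_j-F_{j+1}$, of which $H_j\cup\{k\}$ receives $t_{j+1}(B_j-B_{j+1})$. As $g$ is increasing, it remains to show that
\[t_{j+1}(B_j-B_{j+1})\geq p(F_j-F_{j+1}).\]
For $j=k-1$ this holds because $B_{k-1}=F_{k-1}/(1+v)$ and $u\leq1$. Otherwise let $H_{j+1}\setminus H_j=\{i\}$. By~\eqref{transfer} and $u_i\geq u$,
\[\frac{F_j-F_{j+1}}{B_j-B_{j+1}}=r(Z_{j+1}+u_iE)\leq r(Z_{j+1}+uE)=\frac{t_{j+1}}p.\qedhere\]
\end{proof}

The idea of combining Theorem~\ref{VT} with Gr\"unbaum's inequality comes from recent work on Feige's conjecture~\cite{Fu}. Put $\alpha_k=1-(k/(k+1))^k$.

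\begin{theorem}[Gr\"unbaum~\cite{G}]\label{grun}
Let $k\geq2$ and let $a\in\mathbb R^{k+1}$ be non-zero with $\mu(a)\geq0$. Then $K(a)\leq\alpha_k$. If equality holds, then $\mu(a)=0$ and only one entry of $a$ is larger than the smallest entry.
\end{theorem}

We recall the reason, as we need the case of equality. Suppose that the $a_i$ are not all equal. The variable $U=\sum a_iE_i/\sum E_i$ is a linear function of a uniform point in a $k$-simplex. If $T(x)=\PP(U\geq x)$, then $T^{1/k}$ is concave on the support of $U$ and $T(U)$ is uniform on $[0,1]$. Jensen's inequality gives $T(\EE U)^{1/k}\geq k/(k+1)$. Equality forces $T^{1/k}$ to be affine, so that $U$ attains its minimum on a facet.

The same argument applied to $\log T$ shows that a variable $U$ with a log-concave density satisfies $\PP(U\leq\EE U)\leq1-1/e$, with equality only for a translate of an exponential variable. We need a stable form of this.

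\begin{lemma}\label{stable}
There is an absolute constant $c>0$ such that, for every non-zero vector $a$,
\[K(a)\leq1-\frac1e-c\min\left\{1,\frac{\mu(a)_+}{\sigma(a)}+\frac{\tau(a)^2}{\sigma(a)^2}\right\}+\frac{\mu(a)_-}{\sigma(a)}.\]
\end{lemma}
\begin{proof}
Assume that $\sigma(a)=1$, and put $U=\sum a_i(E_i-1)$, so that $K(a)=\PP(U\leq-\mu(a))$. A log-concave density of variance $1$ is at most $1$~\cite[Lemma 5.5]{LV}. It therefore suffices to show, for every real $\mu\geq0$, that $\PP(U\leq-\mu)\leq1-1/e-c\min\{1,x\}$, where $x=\mu+\tau(a)^2$.

Suppose that $x\leq1/2$. Write $U+\mu=a^*(E-1+R)$ with $R$ independent of $E$. Then $\EE R\geq\mu$, $\EE R^2\geq\tau(a)^2$ and $\EE R^4=O(x^2)$. Since $e^{\min\{z,1\}}\geq1+z+z^2/3-z^4$ for all real $z$,
\[\PP(U>-\mu)=e^{-1}\EE e^{\min\{R,1\}}\geq e^{-1}\big(1+x/3-O(x^2)\big).\]
This proves the claim for $x$ below some absolute constant $x_0$.

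If the claim fails for $x\geq x_0$, there is a sequence of examples with $x\geq x_0$ and $\PP(U\leq-\mu)\to1-1/e$. Here $\mu$ is bounded, by Chebyshev's inequality. On a subsequence, $U$ converges together with all its moments to a log-concave variable. The case of equality above shows that the limit is $E-1$ and that $\mu\to0$. The third moments give $\sum a_i^3\to1$, so $a^*\to1$. Then $x\to0$, a contradiction.
\end{proof}

\section{Fractional matchings}\label{frac}

In this section and the next, asymptotic notation refers to a sequence of pairs of integers $(q,k)$ in which $q\to\infty$, and $k\geq2$ is constant or tends to infinity. We put
\[n=q(k+1),\qquad l_0=\lceil\sqrt q\,\rceil,\qquad \alpha=\lim\alpha_k\in[5/9,\,1-1/e].\]
A random $k$-subset of $[n]$ meets $[q]$ with probability $\alpha+o(1)$. A sequence of families $\G\subseteq\binom{[n]}k$ is \textsl{rich} if $d(\G)\geq\alpha-o(1)$ and the members of $\G$ that avoid $[q]$ have density bounded away from zero. The main result of this section is the following.

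\begin{prop}\label{fractional}
Let $\G$ be rich. There is a $\delta>0$ such that, on a subsequence, some random member $A$ of $\G$ has these properties:
\begin{enumerate}
\item $A$ avoids $[l_0]$;
\item $A$ takes each value with probability at most $1/(\delta\binom nk)$;
\item $\EE|A\cap[l]|\leq(l-\delta\min\{l,q\})/q$ for all $l\in[n]$.
\end{enumerate}
\end{prop}

We begin with the dual statement.

\begin{lemma}\label{weights}
Let $\G$ be rich. There is no sequence of weights $w_1\geq\dots\geq w_n\geq0$ for which $\rho=w([q])/q$ is positive, $w_1\leq\rho\sqrt q$, and
\begin{equation}\label{cover}
\min_{A\in\G}w(A)\geq(k+1)\bar w-o(\rho).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that such weights exist. Fix $\kappa\in(0,1/2)$ such that the members of $\G$ avoiding $[q]$ have density at least $2\kappa$, and put $L=\lfloor(1+\kappa)q\rfloor$. The members avoiding $[L]$ then have density at least $\kappa$.

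Let $y_1,\dots,y_k$ be independent and uniform in $[n]$, and let $N$ be the number of $i$ with $y_i\leq L$. For $\theta=0$ or $0<\theta<w_L$, let $a^\theta$ be the vector in Theorem~\ref{VT} formed after subtracting $\theta$ from each of $w_1,\dots,w_L$. Its entries differ from those of $a^0$ by at most $\theta$, and
\begin{equation}\label{perturb}
\mu(a^\theta)=\mu(a^0)+\theta(L/q-N).
\end{equation}
We will choose $\theta$ so that Theorem~\ref{VT} fails.

\medskip\noindent Case 1: $k$ is constant.

Scale the weights so that $\bar w=1$. Then $\rho\leq k+1$. Some member of $\G$ avoids $[L]$, so~\eqref{cover} gives $w_L\geq1$ for large $q$. The $y_i$ are distinct with probability $1-o(1)$. Thus, with probability at least $\alpha-o(1)$, we have $\mu(a^0)\geq-o(1)$. Suppose that this occurs, and let $0<\theta\leq1/2$.

All entries of $a^\theta$ are at least $-1$. If one is at least $4k$, then
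\[K(a^\theta)\leq\PP(4kE\leq E_1+\dots+E_k)\leq1/4.\]
Otherwise $a^\theta$ lies in the compact set $[-1,-1/2]\times[-1,4k]^k$, on which $K$ is continuous.

If $N\geq2$, then two entries of $a^\theta$ exceed the smallest by at least $1/2$, and $\mu(a^\theta)\geq-k\theta$. By Theorem~\ref{grun} and compactness, we can fix $\theta$ so small that $K(a^\theta)\le\alpha-c$ for all such vectors, with a constant $c>0$. If $N\leq1$, then $\mu(a^\theta)\geq\theta\kappa/2$ by~\eqref{perturb}, and compactness gives the same conclusion after decreasing $c$. Hence $K(a^\theta)\leq\alpha-c$ with probability at least $\alpha-o(1)$, contrary to Theorem~\ref{VT}.

\medskip\noindent Case 2: $k\to\infty$, so that $\alpha=1-1/e$.

Put $c_v=w_v-\bar w$, and scale the weights so that
\begin{equation}\label{norm}
\bar w^2+\frac1q\sum_{v>L}c_v^2=1.
\end{equation}
In particular, $c_v\geq-1$. For a random $k$-subset $A$ of $[L+1,n]$, the sum $c(A)$ has variance at most $2$ and mean
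\[-\frac k{n-L}\,c([L])\leq-\frac{c([L])}q\leq-\rho+2.\]
With probability at least $\kappa$ we have $A\in\G$, and then $c(A)\geq-o(\rho)$. Chebyshev's inequality gives $\rho=O(1)$. Together with $w_1\leq\rho\sqrt q$, this yields
\begin{equation}\label{moments}
\sum_{v\leq L}|c_v|=O(q),\qquad c_L=O(1),\qquad\sum_vc_v^2=O(q^{3/2}).
\end{equation}

Complete $\{y_1,\dots,y_k\}$ to a $k$-set $A$ by adding random new elements. Then $A$ is uniform in $\binom{[n]}k$. Let $r_v$ be the number of $i$ with $y_i=v$, and put $\zeta_v=1_A(v)-r_v$. The $\zeta_v$ are exchangeable and have sum zero. Also
\[\EE\zeta_v^2=\EE\zeta_v(\zeta_v-1)=\EE r_v(r_v-1)\leq q^{-2}.\]
It follows that
\[\EE\Big(c(A)-\sum_ic_{y_i}\Big)^2\leq2q^{-2}\sum_vc_v^2=o(1).\]
So, by~\eqref{cover}, there is an event $\mathcal E$ of probability at least $\alpha-o(1)$ on which $\mu(a^0)\geq-o(1)$.

Fix a large constant $W$. The other constants below do not depend on $W$. Let $T=\sum_i\min\{c_{y_i},1\}$. For $z\geq-1$ we have $e^{-\min\{z,1\}}\leq1-z+\min\{|z|,z^2\}$, so~\eqref{norm} and~\eqref{moments} give $\EE e^{-T}=O(1)$. Also $\EE e^N=O(1)$. Outside an event of probability $O(e^{-W})$ we therefore have $N\le W$ and $T\geq-W$, and consequently
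\begin{equation}\label{top}
\mu(a^0)\geq(a^0)^*-W-2.
\end{equation}

Pass to a subsequence on which $\bar w$ converges and $c_L\to\omega$. If $\omega>0$, take $\theta=W^{-4}$ and $\tau_0=\omega/2$. Then $N\geq2$ implies $\tau(a^\theta)\geq\tau_0$.

If $\omega\leq0$, take $\theta=0$. We claim that $\tau(a^0)\geq\tau_0$ with probability $1-o(1)$, for some constant $\tau_0>0$. This is clear if $\lim\bar w>0$, since $\tau(a^0)\geq\bar w$. Otherwise $\max_{v>L}|c_v|=o(1)$. By~\eqref{norm}, the sum of $c_{y_i}^2$ over the $i$ with $y_i>L$ then has mean $1+o(1)$ and variance $o(1)$. Deleting one term changes it by $o(1)$, and the claim follows. When $\omega\le0$, we also discard the event $\tau(a^0)<\tau_0$.

Write $a=a^\theta$. On $\mathcal E$, outside the discarded events, there are three possibilities.
\begin{enumerate}
\item Suppose that $a^*\geq3W$. Then~\eqref{perturb} and~\eqref{top} give $\mu(a)\geq a^*/2$, so $\mu(a)/\sigma(a)+\tau(a)^2/\sigma(a)^2\geq1/2$.
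\item Suppose that $a^*<3W$ and $\tau(a)\geq\tau_0$. Then $\tau(a)^2/\sigma(a)^2\geq\tau_0^2/(9W^2+\tau_0^2)$, while $\mu(a)_-/\sigma(a)\leq(W^{-3}+o(1))/\tau_0$.
\item Suppose that $a^*<3W$ and $\tau(a)<\tau_0$. Then $\omega>0$ and $N\leq1$. Hence $\mu(a)\geq\kappa W^{-4}/2$ by~\eqref{perturb}, and $\sigma(a)\leq4W$.
\end{enumerate}
In each case, Lemma~\ref{stable} gives $K(a)\leq\alpha-c'W^{-5}$ for a constant $c'>0$. By Theorem~\ref{VT},
\[\alpha-o(1)\leq\PP(\mathcal E)\leq\alpha-c'W^{-5}+O(e^{-W})+o(1).\]
This is false when $W$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fractional}]
Delete the members of $\G$ that meet $[l_0]$. The family is still rich, and the third property now holds automatically for $l\leq l_0$.

If the proposition is false, there is a sequence $\delta\to0$ for which no random member has the second and third properties. The distributions with the second property form a compact convex set. By separation, there are $z_l\geq0$ for $l_0\leq l\leq n$, not all zero, such that every such distribution satisfies
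\[\sum_lz_l\,\EE|A\cap[l]|>\sum_lz_l\,(l-\delta\min\{l,q\})/q.\]
With $w_v=\sum_{l\geq v}z_l$, this says that $\EE w(A)>(k+1)\bar w-\delta\rho$. Hence the members with $w(A)\leq(k+1)\bar w-\delta\rho$ have density less than $\delta$, as otherwise we could take $A$ uniform among them.

Deleting these members leaves a rich family satisfying~\eqref{cover}. The weights are constant on $[l_0]$, so $w_1\leq\rho\sqrt q$. This contradicts Lemma~\ref{weights}.
\end{proof}

\section{Rounding fractional matchings}\label{round}

The main result of this section turns Proposition~\ref{fractional} into the hypothesis of Lemma~\ref{prefix}.

\begin{prop}\label{rounding}
Let $\G$ be rich and let $r=q-o(q)$ be an integer with $r\le q$. There is a $\delta'>0$ such that, on a subsequence, $\G$ has members $A_1,\dots,A_r$, not necessarily distinct, with
\[\sum_{i=1}^r|A_i\cap[l]|\leq\frac{rl}q-\delta'\min\{l,q\}\qquad\text{for all }l\in[n].\]
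\end{prop}

Independent samples are not enough for this. Their total fluctuates by about $\sqrt l$ at a position $l\le n/2$, and this exceeds the available room when $k$ is large. To describe the fluctuations, put $p=k/n$ and
\[X_A(l)=|A\cap[l]|-pl.\]
The next lemma is a weighted Gaussian approximation in the spirit of~\cite{CCHM}. Its proof uses two known facts.
\begin{enumerate}
\item A hypergeometric variable is distributed as a sum of independent Bernoulli variables~\cite{VM}.
\item Let $\xi$ be a sum of independent variables of mean zero, each bounded by $1$ in absolute value. Its quantile coupling with a centred normal variable $\xi'$ of the same variance has $\EE(\xi-\xi')^2$ bounded by an absolute constant~\cite[Theorem 4.1]{Rio}.
\end{enumerate}

\begin{lemma}\label{coupling}
There is an absolute constant $C$ with the following property. For $q\geq2$ and $n=q(k+1)$, there are a function $\lambda:[n]\to[1,\infty)$, linear forms $\Lambda_1,\dots,\Lambda_n$ on some space $\mathbb R^D$, and a vector $h\in\mathbb R^D$. There is also a random triple $(A,G,Z)$, in which $A$ is uniform in $\binom{[n]}k$, $G$ has law $\gamma$, and $\EE Z^2\leq C$. These satisfy:
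\begin{enumerate}
\item $|X_A(l)-\Lambda_l(G)|\leq Z\lambda(l)^{4/3}$ for all $l$;
\item $\|h\|\leq C$, and $\Lambda_l(h)\geq\lambda(l)^{7/5}$ for all $l$;
\item $\min\{l,n-l\}\leq Cq\lambda(l)^3$ for all $l$, and for each $x$ there are at most $2x$ different forms $\Lambda_l$ with $\lambda(l)\leq x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k$ below any given constant, take $D=1$, $\lambda=1$, $\Lambda_l(x)=x$, $h=1$ and $Z=k+|G|$. So assume that $k$ is large. All implied constants in this proof are absolute.

Let $J=\lfloor k^{1/3}/2\rfloor$. Define $\phi(t)=4t^3$ on $[0,1/2]$ and $\phi(t)=1-\phi(1-t)$ on $[1/2,1]$, and put $b_j=\lfloor n\phi(j/J)\rfloor$. For $j\in[J]$, the $j$th \textsl{block} is $[b_{j-1}+1,b_j]$. Let $L_j$ be its length, and put $\lambda=j_*:=\min\{j,J+1-j\}$ on it. Then $L_j\leq n/2$ and
\begin{equation}\label{blocks}
pL_j\asymp j_*^2,\qquad pb_j\asymp j^3,\qquad p(n-b_{j-1})\asymp(J+1-j)^3.
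\end{equation}
In particular, $\vartheta_j=(n-b_j)/(n-b_{j-1})$ satisfies $1-\vartheta_j=O(1/j_*)$.

Let $G=(G_1,\dots,G_{J-1})$ be standard Gaussian. We choose the number of elements of $A$ in each block in turn. Given the earlier choices, the number in block $j<J$ must be hypergeometric, and we take it to be the quantile transform of $G_j$. The elements within the blocks are then chosen uniformly. Write $X=X_A$, and let $\xi_j$ be the number in block $j$ minus its conditional mean. Then
\[X(b_j)=\vartheta_jX(b_{j-1})+\xi_j.\]
The conditional variance of $\xi_j$ is $\hat\sigma_j^2=R_jp_j(1-p_j)$, where
\[R_j=\frac{L_j(n-b_j)}{n-b_{j-1}-1},\qquad p_j=p-\frac{X(b_{j-1})}{n-b_{j-1}}.\]
Put $\sigma_j^2=R_jp(1-p)$, so that $\sigma_j\asymp j_*$. We have
\[|\hat\sigma_j-\sigma_j|\leq(1-\vartheta_j)|X(b_{j-1})|/\sigma_j\quad\text{and}\quad\EE X(b_{j-1})^2=O(j_*^3).\]
With the two facts quoted above, this shows that $\zeta_j=\xi_j-\sigma_jG_j$ satisfies $\EE\zeta_j^2=O(1)$.

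Define linear forms by $V_0=0$ and $V_j(x)=\vartheta_jV_{j-1}(x)+\sigma_jx_j$. Put $\Lambda_l=V_j$ on block $j<J$, and $\Lambda_l=V_{J-1}$ on block $J$. The third property follows from~\eqref{blocks}. Also by~\eqref{blocks}, we have $\frac{n-b_j}{n-b_i}\,i_*^{4/3}=O(j_*^{4/3})$ for $i\leq j<J$. Therefore
\[|X(b_j)-V_j(G)|=\Big|\sum_{i\leq j}\frac{n-b_j}{n-b_i}\zeta_i\Big|=O\big(j_*^{4/3}Z_1\big),\qquad Z_1=\sum_{i<J}|\zeta_i|\,i_*^{-4/3},\]
and $\EE Z_1^2=O(1)$ by the triangle inequality.

Let $M_j$ be the maximum of $|X(l)-X(b_{j-1})|$ over block $j$. It has the same law as $\max_{l\leq L_j}|X(l)|$. The process $X(l)/(n-l)$ is a martingale, so Doob's inequality gives
\[\EE M_j^4=O\big(\EE X(L_j)^4\big)=O(j_*^4).\]
Hence $Z_2=\max_jM_jj_*^{-4/3}$ satisfies $\EE Z_2^4=O(\sum_j j_*^{-4/3})=O(1)$. The first property holds with $Z$ a constant multiple of $Z_1+Z_2$.

Finally, define $h$ by the equations $V_j(h)=j_*^{7/5}$ for $j\in[J-1]$. Then $\sigma_jh_j=O(j_*^{2/5})$, so $h_j=O(j_*^{-3/5})$ and $\|h\|=O(1)$.
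\end{proof}

A family of density above $1/2$ contains two sets whose fluctuations are nearly opposite. The next lemma shows that their sum can be made to cancel a small multiple of almost any given fluctuation.

\begin{lemma}\label{absorb}
There are absolute constants $C_1\ge1$ and $c_1>0$ with the following property. Let $d(\G)\geq0.54$ and $0<\eps<1$. Then there is a set $\D\subseteq\mathbb R^D$ with $\gamma(\D)\geq1-C_1\eps^2$ such that, for each $x\in\D$, some $B,B'\in\G$ satisfy
\[X_B(l)+X_{B'}(l)+2\eps\Lambda_l(x)\leq C_1-c_1\lambda(l)^{7/5}\qquad\text{for all }l.\]
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of $g\in\mathbb R^D$ for which some $B\in\G$ has $|X_B(l)-\Lambda_l(g)|\leq C_0\lambda(l)^{4/3}$ for all $l$. By Lemma~\ref{coupling}, $\gamma(\Omega)\geq0.53$ for a large absolute constant $C_0$. Since $\|h\|\leq C$, we have $\gamma(\Omega+c_1h)\geq0.52$ for a small absolute constant $c_1$. Define
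\[f(x)=\PP\big(\sqrt{1-\eps^2}\,G-\eps x-c_1h\in\Omega\big).\]
Up to the sign of $x$, this is the Gaussian noise operator with correlation $\eps$ applied to the indicator of $\Omega+c_1h$. Under $\gamma$, it therefore has mean at least $0.52$ and variance at most $\eps^2/4$. So $\D=\{x:f(x)>1/2\}$ has measure $1-O(\eps^2)$.

Let $x\in\D$. By the symmetry of $G$, there is a $g$ for which both of the points $\pm\sqrt{1-\eps^2}\,g-\eps x-c_1h$ lie in $\Omega$. The corresponding sets $B$ and $B'$ satisfy
\[X_B(l)+X_{B'}(l)\leq-2\eps\Lambda_l(x)-2c_1\lambda(l)^{7/5}+2C_0\lambda(l)^{4/3}.\]
The lemma follows because $7/5>4/3$.
\end{proof}

Let $M$ be a positive integer. A $k$-set $A$ is \textsl{$M$-tame} for $\G$ if there are $B,B'\in\G$ with $X_A(l)+M(X_B(l)+X_{B'}(l))\leq C_1M$ for all $l$.

\begin{lemma}\label{tame}
If $d(\G)\geq0.54$, then the $k$-sets that are not $M$-tame for $\G$ have density at most $C_2/M^2$, where $C_2$ is an absolute constant.
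\end{lemma}
\begin{proof}
Take $\eps=1/(2M)$ in Lemma~\ref{absorb}. The set $A$ of Lemma~\ref{coupling} is $M$-tame whenever $G\in\D$ and $Z\leq c_1M$. Each of these conditions fails with probability $O(M^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rounding}]
Take $\delta<1$ and the subsequence from Proposition~\ref{fractional}. Put
\[t=\left\lfloor\frac{\delta q}{400(C_1+1)}\right\rfloor,\qquad r'=r-2t\geq q/2,\qquad\eps=\frac{\sqrt{r'}}{2t}=o(1).\]
The members of $\G$ that avoid $[q/100]$ have density at least $5/9-1/100-o(1)>0.54$. Let $\D$ be the set given by Lemma~\ref{absorb} for this subfamily.

Choose independent triples $(A_i,G_i,Z_i)$ for $i\in[r']$ as follows. The set $A_i$ has the law in Proposition~\ref{fractional}. Given $A_i$, the pair $(G_i,Z_i)$ has its conditional law from Lemma~\ref{coupling}. Each triple has density at most $1/\delta$ with respect to the law of $(A,G,Z)$. Define
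\[S=\frac1{\sqrt{r'}}\sum_i(G_i-\EE G_i),\qquad T(l)=\sum_i|A_i\cap[l]|,\]
\[R(l)=T(l)-\EE T(l)-\sqrt{r'}\,\Lambda_l(S).\]
We need three estimates.

First, $S\in\D$ with probability $1-o(1)$. The relative entropy of $G_i$ with respect to $\gamma$ is at most $\log(1/\delta)$, and centring does not increase it. By the entropy power inequality~\cite{CT}, the differential entropy of $S$ is at least that of $G_i-\EE G_i$. These two vectors have the same second moment, so $S$ also has relative entropy at most $\log(1/\delta)$. The data processing inequality now gives
\[\PP(S\notin\D)\leq\frac{\log(2/\delta)}{\log(1/(C_1\eps^2))}=o(1).\]

Second, for each fixed $x$, with probability $1-o(1)$ we have
\begin{equation}\label{lln}
T(l)-\EE T(l)=o(\min\{l,q\})\quad\text{uniformly when }\min\{l,n-l\}\leq xq.
\end{equation}
Indeed, $T$ is increasing and vanishes on $[l_0]$, and $\EE T$ grows by at most $1/\delta$ at each step. In the stated range, $T(l)$ has variance $O(\min\{l,q\})$. So it is enough to apply Chebyshev's inequality along two progressions. One is geometric, starting at $l_0$ with ratio close to $1$. The other is arithmetic, ending at $n$ with difference a small multiple of $q$.

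Third, with probability at least $1/2$,
\begin{equation}\label{rest}
R(l)\leq t+c_1t\lambda(l)^{7/5}\qquad\text{for all }l.
\end{equation}
To see this, note that $|R(l)|\leq\lambda(l)^{4/3}\sum_i(Z_i+\EE Z_i)$ by Lemma~\ref{coupling}. With probability at least $3/4$ the sum is $O(q)$, which is $O(t)$. This gives~\eqref{rest} when $\lambda(l)$ exceeds a suitable constant. For the remaining $l$, only boundedly many forms $\Lambda_l$ occur, and each $\Lambda_l(S)$ has mean zero and bounded variance. Together with~\eqref{lln}, this shows that $R(l)=o(q)$ uniformly for these $l$, with probability $1-o(1)$.

Fix an outcome for which all three estimates hold. Let $B$ and $B'$ be the sets given by Lemma~\ref{absorb} for $x=S$. We take $A_1,\dots,A_{r'}$ together with $t$ copies of each of $B$ and $B'$. Since $2t\eps=\sqrt{r'}$, the terms in $\Lambda_l(S)$ cancel, and~\eqref{rest} gives
\[T(l)-\EE T(l)+t\big(X_B(l)+X_{B'}(l)\big)\leq(C_1+1)t.\]
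For $l>q/100$, the total number of elements of our $r$ sets in $[l]$ is therefore at most
\[\frac{r'}q(l-\delta\min\{l,q\})+2tpl+(C_1+1)t\leq\frac{rl}q-\frac\delta4\min\{l,q\}.\]
For $l\leq q/100$, the sets $B$ and $B'$ contribute nothing, and the same bound follows from~\eqref{lln}. So we may take $\delta'=\delta/4$.
\end{proof}

\section{Matchings of sets}\label{sets}

We now prove Theorem~\ref{main}. Put $q=s+1$.

We first recall a standard reduction. Let $\F$ be shifted, with $\nu(\F)\leq s$, $k\ge2$ and $n\geq qk$. Define
\[\F'=\{A\in\F:n\notin A\},\qquad\F''=\{A\setminus\{n\}:n\in A\in\F\}.\]
Both families have matching number at most $s$. For $\F''$, this is because $q$ disjoint members could be extended by $q$ distinct unused elements to disjoint members of $\F$. Also $|\F|=|\F'|+|\F''|$, and the bound in the theorem satisfies the same recurrence.

\begin{proof}[Proof of the bound in Theorem~\ref{main}]
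Suppose that there are counterexamples for infinitely many $s$. For each such $s$, choose a shifted counterexample $\F$ with $n$ as small as possible. The bound holds for $k\leq2$ by~\cite{EG}, so $k\geq3$. The reduction above shows that $n=q(k+1)$. Pass to a subsequence on which $k$ is constant or tends to infinity. Then $d(\F)\geq\alpha-o(1)$.

Let $Y=[s+1,n]$, so that $|Y|=qk+1$. Let $\F_0=\F\cap\binom Yk$, and for $i\in[s]$ let
\[\F_i=\left\{B\in\binom Y{k-1}:B\cup\{i\}\in\F\right\}.\]
Write $\beta$ for the density of $\F_0$ in $\binom Yk$, and $1-\eta_i$ for the density of $\F_i$ in $\binom Y{k-1}$. Since $\F$ is shifted, $\F_1\supseteq\dots\supseteq\F_s$. Since $|\F|>|\C_{[s]}|$, we have $|\F_0|>\binom{|Y|}{k-1}\sum_i\eta_i$. Hence $\beta>0$ and
\begin{equation}\label{loss}
\sum_{i=1}^s\eta_i<\frac{sk+2}k\,\beta\leq q\beta.
\end{equation}
After passing to a further subsequence, we are in one of three cases.

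\medskip\noindent Case 1: $\beta$ is bounded away from zero.

Here $\F$ is rich. Proposition~\ref{rounding} with $r=q$, followed by Lemma~\ref{prefix}, gives $\nu(\F)\geq q$. This is a contradiction.

\medskip\noindent Case 2: $\beta\to0$ and $q\beta$ is bounded away from zero.

Put $b=\lceil10q\beta\rceil$, so that $b=O(q\beta)=o(q)$. By~\eqref{loss}, $\eta_{s-b}\leq0.1$. Let $Y'=Y\setminus\{n\}$. Restricting a shifted family to the sets that avoid the last element does not decrease its density. As $|Y'|=qk$, the results of Section~\ref{round} apply to $\binom{Y'}{k-1}$, with $k-1$ in place of $k$.

Let $\G$ consist of the members of $\F_{s-b}$ that lie in $Y'$ and avoid its first $\lfloor q/100\rfloor$ elements. Its density is at least $0.89$. Its members that avoid the first $q$ elements have density at least $1/e-0.11-o(1)$, so $\G$ is rich. Let $M=\lceil(2C_2/\beta)^{1/2}\rceil$, and call a $(k-1)$-subset of $Y'$ tame if it is $M$-tame for $\G$. By Lemma~\ref{tame}, the sets that are not tame have density at most $\beta/2$.

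We claim that $\F$ has $b+1$ pairwise disjoint members $A_0,\dots,A_b$ that avoid $[s-b]$, each consisting of a tame set and one further element. Let $\mathcal H$ be the family of members of $\F_0$ that lie in $Y'$ and contain a tame set. Its density in $\binom{Y'}k$ is at least $\beta/2$. If $\nu(\mathcal H)>b$, the claim holds.

Otherwise, Theorem~\ref{shadow} shows that $\partial\mathcal H$ has density at least $s\beta/(2b)$ in $\binom{Y'}{k-1}$, which is bounded away from zero. The same is true of the tame members of $\partial\mathcal H$ that avoid $s+1$. Averaging over all choices of $q$ disjoint $(k-1)$-subsets of $Y'$, and using $b=o(q)$, we find $b+1$ such members that are pairwise disjoint. Add the elements $s-b+1,\dots,s+1$ to them, one to each. The resulting sets lie in $\F$ because $\F$ is shifted. This proves the claim.

For each of the $b+1$ tame sets, take $M$ copies of each of the two members of $\G$ given by the definition of tameness. Together with $A_0,\dots,A_b$, we now have
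\[t=(b+1)(2M+1)=O(q\sqrt\beta)=o(q)\]
sets. Among the first $l$ elements of $Y'$, they have a total of at most $tl/q+(C_1+1)t$ elements. Proposition~\ref{rounding} supplies $q-t$ further members of $\G$.

For $l>q/100$, all $q$ sets together have at most
\[l-\delta'q/100+(C_1+1)t\leq l\]
elements among the first $l$ elements of $Y'$. For $l\leq q/100$, only the disjoint sets $A_0,\dots,A_b$ contribute, so the total is again at most $l$.

Exactly $s-b$ of our sets come from $\G$. Add the elements $1,\dots,s-b$ to these, one to each. We obtain $q$ members of $\F$ in which each element of $[s]$ is used at most once. They satisfy the hypothesis of Lemma~\ref{prefix}, a contradiction.

\medskip\noindent Case 3: $q\beta\to0$.

For $B\in\binom Yk$, let $g_i(B)=1$ if $B$ contains no member of $\F_i$, and let $g_i(B)=0$ otherwise. Put $g=\sum_ig_i$. By~\eqref{loss}, under the uniform measure on $\binom Yk$ we have
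\[\EE g\leq q\beta,\qquad\EE g^2\leq sq\beta\leq2s^2\beta.\]
Let $Tg(A)$ be the average of $g$ over the $k$-subsets of $Y\setminus A$.

Given $A\in\F_0$, choose disjoint $k$-subsets $B_1,\dots,B_s$ of $Y\setminus A$ uniformly at random. Since $\nu(\F)\leq s$, we always have $\sum_ig_i(B_i)\geq1$. Taking expectations gives $Tg(A)\geq1$. Thus $\beta\leq\PP(Tg\geq1)$.

The operator $T$ is the normalized adjacency matrix of a Kneser graph. Its eigenvalue on the $j$th eigenspace is $(-1)^j\prod_{i<j}\frac{k-i}{sk+1-i}$, which has absolute value at most $s^{-j}$ (see~\cite{GM}). We can therefore write $Tg=\EE g+U+V$, where
\[\EE U^2\leq2\beta,\qquad\EE V^2\leq2\beta/s^2,\]
and $U(A)=\sum_{v\in A}u_v$ for some numbers $u_v$ with sum zero.

Put $Q=\sum_vu_v^2$. Then $\EE U^2\geq Q/(2q)$. Hoeffding's comparison with sampling with replacement~\cite[Theorem 4]{H} gives $\EE U^4\leq(1/q+3/q^2)Q^2$. Hence $\EE U^4\leq16q(\EE U^2)^2\leq64q\beta^2$. As $\EE g<1/3$ for large $s$,
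\[\beta\leq\PP(U\geq1/3)+\PP(V\geq1/3)=O(q\beta^2)+O(\beta/s^2)=o(\beta).\]
This contradiction completes the proof of the bound.
\end{proof}

\begin{proof}[Proof of the case of equality in Theorem~\ref{main}]
Let $n>q(k+1)$ and let $\F$ attain the bound. We use induction on $k$, the case $k=1$ being clear.

Suppose first that $\F$ is shifted. The bound applies to both $\F'$ and $\F''$, so $\F''$ attains it. By induction, and since $\F''$ is shifted, it consists of all $(k-1)$-subsets of $[n-1]$ that meet $[s]$. As $\F$ is shifted, it follows that $\F\supseteq\C_{[s]}$, and so $\F=\C_{[s]}$.

It remains to check that if $\nu(\F)\le s$ and the $(i,j)$-shift of $\F$ is $\C_S$, then $\F$ has the same form. We have $\F=\C_S$ unless $i\in S$ and $j\notin S$. In that case, $\F$ contains every $k$-set that meets $S\setminus\{i\}$ or contains $\{i,j\}$. For each $(k-1)$-set $B$ avoiding $S\cup\{j\}$, it contains exactly one of $B\cup\{i\}$ and $B\cup\{j\}$.

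Suppose that both choices occur. The Kneser graph on these sets $B$ is connected, so $\F$ has two disjoint members $B\cup\{i\}$ and $B'\cup\{j\}$. These extend to $s+1$ disjoint members by using the elements of $S\setminus\{i\}$, which is impossible. Hence $\F$ is $\C_S$ or $\C_{(S\setminus\{i\})\cup\{j\}}$.
\end{proof}

\section{Matchings of multisets}\label{multi}

The passage to multisets follows~\cite{MP}. It uses the homomorphism from the Kneser graph given by the next proposition.

\begin{prop}[Meagher and Purdy~\cite{MP0}]\label{hom}
Let $n=m+k-1$. There is a bijection $f$ from $\binom{[n]}k$ to the $k$-multisets of $[m]$ such that $f(B)$ has support $B\cap[m]$ for every $B$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{mainmulti}]
The map $f$ sends disjoint sets to disjoint multisets, so $\nu(f^{-1}(\G))\leq s$. The condition $m\geq s(k+1)+2$ is equivalent to $n\geq(s+1)(k+1)$. Thus Theorem~\ref{main} gives the bound, and the multisets that meet a fixed $s$-set attain it.

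If $m>s(k+1)+2$ and equality holds, then $f^{-1}(\G)=\C_S$ for some $s$-set $S$. Suppose that $S\not\subseteq[m]$. Then $\C_S$ contains $\{x\}\cup[m+1,n]$ for every $x\in[m]$, and the images of these sets are $m>s$ pairwise disjoint multisets. This is impossible, so $S\subseteq[m]$ and $\G$ has the stated form.
\end{proof}

The coefficient $s$ of $k$ in Theorem~\ref{mainmulti} cannot be lowered. Fix $s$ and $0<x<s$, and let $m=\lfloor xk\rfloor$ with $k\to\infty$. By Proposition~\ref{hom}, almost every $k$-multiset has support of size $(1+o(1))m/(x+1)$, which is larger than $m/(s+1)$. No $s+1$ of these multisets are pairwise disjoint. In contrast, the proportion of multisets that meet $[s]$ tends to $1-(x/(x+1))^s$, which is less than $1$.

\section{Open questions}\label{open}

Theorem~\ref{main} does not prove the whole conjecture. For $s\geq s_0$, it leaves the range $(s+1)k\leq n<(s+1)(k+1)$. When $k$ and $s$ are both large, the two terms in~\eqref{emc} cross inside this range, near $n=(s+1)k+0.459s$. Theorem~\ref{CSW} covers the range when $s$ is large compared with $k$, and the values of $n$ closest to $(s+1)k$ are studied in~\cite{KK}. To treat it for all $k$ by our method, one would need a version of Lemma~\ref{weights} that allows for both extremal families. One would also need an exact argument for families close to $\binom{[(s+1)k-1]}k$.

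We have not computed $s_0$, and our argument by contradiction would not give a useful value. Small values of $s$ seem to need a different approach, since the rounding in Section~\ref{round} relies on having many sets to sample.

Finally, Hajnal and Rothschild~\cite{HR} considered families in which no $s+1$ members pairwise share fewer than $t$ elements. Our proof depends on shifting through Lemma~\ref{prefix}, and the extremal families for $t>1$ need not be shifted. We do not know a comparable theorem for that problem, either for sets or for multisets.

\end{document}
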